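# Spherical maximal operators for the Carnot–Carathéodory metric on nilpotent Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a Carnot group of any step, and let $M$ be the maximal operator generated by the averages over the spheres of the Carnot–Carathéodory metric. We show that $M$ is bounded on $L^p(G)$ for $p>4$, and for $p>2$ if the dimension of $[G,G]$ is at least twice the step. For groups of step two and dimension $n$ we obtain the optimal range $p>n/(n-1)$. The pointwise ergodic theorem for these spheres follows. Nothing is assumed about the regularity of the spheres or about abnormal geodesics.

## 1. Introduction

Let $G$ be a Carnot group of step $s\ge2$, identified by the exponential map with its Lie algebra
$$\mathfrak g=\mathfrak g_1\oplus\dots\oplus\mathfrak g_s,\qquad[\mathfrak g_1,\mathfrak g_j]=\mathfrak g_{j+1}.$$
Put $\mathfrak g'=[\mathfrak g,\mathfrak g]$, $n=\dim\mathfrak g$ and $m=\dim\mathfrak g'$. The dilation $\delta_t$ acts on $\mathfrak g_j$ by $t^j$ and multiplies Haar measure by $t^Q$.

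An inner product on $\mathfrak g_1$ determines the Carnot–Carathéodory metric. Let $\varrho(y)$ be the distance from $y$ to the identity. The unit sphere $S$ carries a unique measure $\sigma$ such that
$$\int f\,dy=\int_0^\infty\!\!\int_Sf(\delta_t\omega)\,d\sigma(\omega)\,t^{Q-1}dt,$$
and we normalize $dy$ so that $\sigma(S)=1$. For continuous $f$ with compact support define
$$A_tf(x)=\int_Sf(x\,\delta_t\omega)\,d\sigma(\omega),\qquad Mf(x)=\sup_{t>0}|A_tf(x)|.$$

**Theorem 1.** *If $p>\max\{2,\,1+2s/m\}$, then $M$ extends to a bounded operator on $L^p(G)$.*

**Theorem 2.** *If $s=2$, then $M$ extends to a bounded operator on $L^p(G)$ if and only if $p>n/(n-1)$.*

Since $m\ge s-1$, the two theorems together cover $p>4$ on every $G$. They cover $p>2$ on every free nilpotent group except those of rank two and step three or four.

**Corollary.** *Let $p<\infty$ be in the range of either theorem. If $f\in L^p_{loc}(G)$, then $A_tf\to f$ almost everywhere as $t\to0$. If $G$ acts ergodically on a probability space $X$, preserving the measure, and $f\in L^p(X)$, then*
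$$\lim_{t\to\infty}\int_Sf(x\cdot\delta_t\omega)\,d\sigma(\omega)=\int_Xf\quad\text{for almost every }x.$$

*Remarks.* (i) The Euclidean theorems are due to Stein [23] and Bourgain [5]. On nilpotent groups most attention has gone to spheres lying in $\mathfrak g_1$. These were treated by Nevo and Thangavelu [18], Müller and Seeger [14], Narayanan and Thangavelu [15] and, on groups of step two with $\dim\mathfrak g_1\ge3$, by Ryu and Seeger [20]. See [10], [19] for perturbations, and [9] for lacunary radii in any step. We do not treat those spheres here.

(ii) Korányi spheres were studied by Cowling [6], Fischer [7] and Srivastava [22]. They are smooth, and the proofs rest on spherical functions or on rotational curvature (cf. [21]). The metric spheres have singularities, the distance need not be semiconcave [12], and it is unknown in general whether the endpoints of abnormal minimizers form a null set (cf. [11]). As far as we know, no $L^p$ bound with $p<\infty$ was available for $M$ on general groups of step two, or in higher step.

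(iii) Ergodic theorems for spheres are surveyed by Nevo [17]. For balls in groups of polynomial growth see Tessera [25].

(iv) The condition $p>n/(n-1)$ is necessary on every $G$. Indeed $\varrho$ is smooth on a dense open set [1], so Stein's example $|y|^{1-n}(\log\frac1{|y|})^{-1}1_{|y|\le1/2}$ applies. We do not know the optimal range for $s\ge3$.

(v) We use no Fourier integral operators. The noncommutativity of $G$ and of its dilations yields, for arbitrary kernels, an $L^2$ estimate that just fails to control $M$ (§4). This uses localization operators from the orbit method, in the form employed by Nelson and Venkatesh [16]. A power gain then comes from the eikonal equation $|\nabla\varrho|=1$ (§5). To exploit it we prove that the horizontal gradient of $\varrho$ has positive Besov regularity on every Carnot group (§3).

*Notation.* We write $y=(a,v)\in\mathfrak g_1\oplus\mathfrak g'$, and $|\cdot|$ is a Euclidean norm extending the one on $\mathfrak g_1$. The $X_j$ are orthonormal left invariant fields from $\mathfrak g_1$, $\nabla=(X_j)$ and $L=-\sum X_j^2$. The generator of the dilations is $E$, and $\Omega=\{1/2\le\varrho\le2\}$. Recall that $|\nabla\varrho|=1$ almost everywhere [13]. Averages are denoted by $\operatorname{av}$, and $\|T\|_p$ is the operator norm on $L^p$. Constants $C$ in exponents do not depend on $\varepsilon$.

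## 2. Preliminary decompositions

For a kernel $K$ set
$$A[K]f(x,t)=\int f(x\,\delta_ty)K(y)\,dy.$$
Let $M[K]f$ and $M_0[K]f$ be the suprema of $|A[K]f|$ over $t>0$ and over $1\le t\le2$. All our kernels are supported in a fixed compact set. By translation invariance we may therefore restrict $x$ to a fixed compact set when estimating $M_0[K]$. Note that
$$t\partial_tA[K]f=-A[(E+Q)K]f,\qquad M_0[K]f(x)\lesssim\|K\|_{p'}\|f\|_p.\tag{2.1}$$

Let $\vartheta\in C_c^\infty(-\frac12,\frac12)$ equal $1$ near $0$, and let $\widehat\Psi_0\in C_c^\infty(-1,1)$ equal $1$ on $[-\frac12,\frac12]$. For dyadic $\lambda\ge1$ define
$$\sigma^\lambda=\lambda\Psi_0(\lambda\log\varrho)\,\vartheta(\log\varrho)\,\varrho^{-Q},\qquad K^\lambda=\sigma^{2\lambda}-\sigma^\lambda=\lambda\Psi(\lambda\log\varrho)\,\vartheta(\log\varrho)\,\varrho^{-Q}.$$
Here $\widehat\Psi$ is supported in $\frac12\le|\tau|\le2$. Then $\sigma=\sigma^1+\sum K^\lambda$ weakly, and $M[\sigma^1]$ is dominated by the Hardy–Littlewood operator $M_{HL}$. In terms of the annuli $\alpha_h=h^{-1}1_{\{|\log\varrho|\le h\}}$, $0<h\le1$, we have
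$$|K^\lambda|\lesssim\sum_{1\le2^k\le\lambda}2^{-k}\alpha_{2^k/\lambda}.\tag{2.2}$$
The next three propositions are proved in §§5, 6 and 7.

**Proposition 2.1.** *There are $2<p_1<\infty$ and $c>0$ such that $\|M_0[K^\lambda]\|_{p_1}\lesssim\lambda^{-c}$.*

**Proposition 2.2.** *If $p\ge2$ and $p>1+2s/m$, then $\|M_0[\alpha_h]\|_p\lesssim_\varepsilon h^{-\varepsilon}$ for all $\varepsilon>0$.*

**Proposition 2.3.** *If $s=2$ and $p=n/(n-1)$, then $\|M[\alpha_h]\|_p\lesssim_\varepsilon h^{-\varepsilon}$ for all $\varepsilon>0$.*

We pass from $M_0$ to $M$ by a standard lemma (compare [14, §§3, 6]).

**Lemma 2.4.** *Let $\lambda\ge2$ and $|K|+|\nabla K|\le\lambda^C$. For $2\le p<\infty$ and every $N$,*
$$\|M[K]\|_p\lesssim(\log\lambda)\big(\|M_0[K]\|_p+\lambda^{-N}\big).$$
*If also the Euclidean gradient of $K$ is $O(\lambda^C)$, then $M[K]$ has weak type $(1,1)$ with constant $O\big((\log\lambda)(1+\|K\|_1+\|EK\|_1)\big)$.*

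*Proof.* Let $H_k=\exp(-4^kL)$, and let $J$ be a large multiple of $\log\lambda$. For $2^k\le t\le2^{k+1}$ write
$$f=H_{k+J}f+(H_{k-J}-H_{k+J})f+(f-H_{k-J}f).$$
By the Gaussian bounds for the heat kernel and its gradient, the first and last terms contribute $O\big((|\int K|+\lambda^{-N})M_{HL}f\big)$. Testing on a large ball gives $|\int K|\lesssim\|M_0[K]\|_p$. For the middle terms use scaling and
$$\sum_k\|(H_{k-J}-H_{k+J})f\|_p^p\lesssim J^p\|f\|_p^p,$$
which follows by interpolation between $p=2$ and $p=\infty$.

For the second assertion let $K^*=\sup_{1\le t\le2}t^{-Q}|K\circ\delta_{1/t}|$, so that $\|K^*\|_1\lesssim\|K\|_1+\|EK\|_1$. Then $M[K]$ is dominated by the supremum over the dyadic dilates of $K^*$. That operator is bounded on $L^\infty$ and satisfies Hörmander's condition with the stated constant, so Calderón–Zygmund theory [24] applies. ∎

*Proof of the theorems and the corollary.* Interpolate Proposition 2.1 with the trivial $L^\infty$ bound and, using (2.2), with Proposition 2.2. By Lemma 2.4,
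$$\|M[K^\lambda]\|_p\lesssim\lambda^{-c(p)},\qquad c(p)>0,\tag{2.3}$$
for finite $p$ in the range of Theorem 1. If $s=2$, interpolation with Proposition 2.3 extends (2.3) to $p>n/(n-1)$. Summation and Remark (iv) prove both theorems.

As usual it follows that, for Borel $f\in L^p$ and almost every $x$, $A_tf(x)$ is defined and continuous for all $t>0$. Density gives the differentiation theorem.

For the ergodic theorem, (2.3) and transference [17, §6] show that the ergodic maximal operator of $\sigma-\sigma^\lambda$ has norm $O(\lambda^{-c})$. So it suffices to prove convergence for the bounded kernel $\sigma^\lambda$. Its maximal operator is bounded, and its dilates are asymptotically invariant in $L^1(G)$. Convergence therefore holds on the dense span of the constants and the functions $F(xg)-F(x)$, $F\in L^\infty(X)$, and hence on $L^p(X)$. ∎

## 3. Regularity of the horizontal gradient

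**Theorem 3.1.** *There is $c>0$ such that, for $g$ near the identity,*
$$\int_\Omega|\nabla\varrho(yg)-\nabla\varrho(y)|\,dy\lesssim\varrho(g)^c.$$
*The same holds with $gy$ in place of $yg$.*

The proof is an improvement of flatness in the spirit of De Giorgi. Let $F$ be the free nilpotent group of step $s$ generated by $\mathfrak g_1$, with metric balls $B_r$ about the identity. Let $u$ be the pullback of $\varrho$ to $F$. We use two properties of $u$. First, $|\nabla u|\le1$. Second, from each point with $u\ge1$ there issues a horizontal curve of unit speed and unit length along which $u$ decreases at unit rate.

Invertible linear maps of $\mathfrak g_1$ extend to automorphisms of $F$, and $T'B_1\subset TB_r$ whenever $T^{-1}T'$ has norm at most $r$ on $\mathfrak g_1$. For a unit vector $e$ and $0<\ell,\theta\le1$, let $T(e,\ell,\theta)$ act by $\ell$ on $e$ and by $\theta\ell$ on $e^\perp$.

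A *box* $b$ is given by a point $y$ and such a map $T$. We write $rb=yTB_r$, identify $b$ with $1b$, and always require $10b\subset\{u\ge1\}$. The *width* of $b$ is $\theta\ell$, and its *excess* is
$$\mathcal E(b)=\big(\operatorname{av}_{10b}(1-e\cdot\nabla u)\big)^{1/2}.$$
Note that $|\nabla u-e|^2\le2(1-e\cdot\nabla u)$.

**Lemma 3.2.** *For small $\varepsilon>0$ there is $r_0>0$ with the following property. If $\mathcal E(b)\le2\theta$, there is $r\in[r_0,10^{-2}]$ such that each $y\in2b$, outside a set of measure $\varepsilon|2b|$, has a unit vector $e_y$ with*
$$|e_y-e|\le\theta/r_0,\qquad\operatorname{av}_{yTB_{3r}}(1-e_y\cdot\nabla u)\le\varepsilon^2\theta^2.$$

*Proof.* Let $y_0$ be the center of $b$, and set
$$w(x)=\theta^{-2}\ell^{-1}\big(u(y_0Tx)-\ell\,e\cdot a(x)\big),$$
where $a(x)$ is the $\mathfrak g_1$ component of $x$. Then $\|\nabla w\|_{L^1(B_{10})}\lesssim1$. By the Poincaré and Rellich theorems [8], these functions are precompact in $L^1(B_5)$ modulo constants.

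If $w_\infty$ is a limit, then $\nabla w_\infty$ is a measure. Lebesgue differentiation of this measure and the Poincaré inequality show that, for almost every $x$, the function $w_\infty$ has mean distance $o(r)$ on $xB_{10r}$ from an affine function of $a$. By compactness, for any $\varepsilon'>0$ each $w$ has a scale $r\ge r_0(\varepsilon,\varepsilon')$ at which this mean distance is at most $\varepsilon'r$, for all $x\in B_2$ outside a set of relative measure $\varepsilon/2$.

We discard a further set of relative measure $\varepsilon/2$ by Chebyshev's inequality, and rename $r\ell$ as $\ell$. At each remaining $y$ there are $\xi\in\mathfrak g_1$ and a constant such that $\phi=u-\xi\cdot a-\mathrm{const}$ satisfies
$$\operatorname{av}_{yTB_{10}}(1-e\cdot\nabla u)\lesssim\theta^2/\varepsilon,\qquad\operatorname{av}_{yTB_{10}}|\phi|\lesssim\varepsilon'\theta^2\ell.\tag{3.1}$$

Fix a nonnegative bump function equal to $1$ on $B_3$ and supported in $B_4$, and transport it to this box. Let $\bar\xi$ be the corresponding mean of $\nabla u$. Integration by parts gives $|T(\bar\xi-\xi)|\lesssim\varepsilon'\theta^2\ell$, so we may assume $\xi=\bar\xi$. Then $|\xi|\le1$ and $1-e\cdot\xi\lesssim\theta^2/\varepsilon$. Write $\xi=|\xi|e_y$. We have
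$$|e_y-e|\lesssim\theta\varepsilon^{-1/2},\qquad\operatorname{av}_{yTB_3}(1-e_y\cdot\nabla u)\lesssim1-|\xi|.$$
It remains to show that $1-|\xi|\le\varepsilon^3\theta^2$ if $\varepsilon'$ is small enough.

Suppose not. Pick $y_1\in yTB_1$ with $\phi(y_1)\lesssim\varepsilon'\theta^2\ell$, and follow a descending curve from $y_1$. If its velocity is $-c(t)$, then $\phi$ decreases at the rate
$$1-\xi\cdot c\ge\max\{\varepsilon^3\theta^2,\ \tfrac18|c-e_y|^2\}.$$
Stop when $\phi$ has dropped by $\eta\varepsilon^3\theta^2\ell$. This takes time at most $\eta\ell$, and by Cauchy–Schwarz $\int|c-e_y|\,dt\lesssim\eta\theta\ell$. For small $\eta=\eta(\varepsilon)$ the endpoint $y_2$ therefore lies in $yTB_2$. For small $\varepsilon'$ it satisfies $\phi(y_2)\le-\frac12\eta\varepsilon^3\theta^2\ell$.

For a fixed large $N$ the set
$$\mathcal S=\{\exp c_1\cdots\exp c_N:\ c_i\in\mathfrak g_1,\ |c_i-e_y|\le\tfrac12\}$$
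has positive measure, because the product map $\mathfrak g_1^N\to F$ is polynomial and onto. By rotation invariance this measure does not depend on $e_y$.

Let $T'=T(e_y,\ell,\theta)$. Each $c=T'c_i$ satisfies $|c|-\xi\cdot c\lesssim\theta^2\ell/\varepsilon$. Hence, for small $\eta'=\eta'(\varepsilon)$, the set $y_2\delta_{\eta'}T'\mathcal S$ lies in $yTB_3$, and $\phi\le-\frac14\eta\varepsilon^3\theta^2\ell$ on it. Its relative measure is bounded below in terms of $\varepsilon$. This contradicts (3.1) for small $\varepsilon'$. ∎

*Proof of Theorem 3.1.* Lift $g$ to an element of $F$ with the same norm $d$, and put $O(y)=|\nabla u(yg)-\nabla u(y)|$. For boxes of width at least $d$ we have $\operatorname{av}_bO\lesssim\mathcal E(b)$. Hence there is a smallest finite $\Gamma$ such that, for all these boxes,
$$\operatorname{av}_bO\le\Gamma\,(d/\theta\ell)^c\,(\theta+\mathcal E(b)).\tag{3.2}$$
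We show that $\Gamma\lesssim1$ for a suitable $c>0$.

If $T'B_{10}\subset TB_1$, we may *subdivide* $b$ into the boxes $b'=(y',T')$, $y'\in2b$. For nonnegative $\psi$, Fubini's theorem gives, with absolute constants,
$$\operatorname{av}_b\psi\lesssim\operatorname{av}_{y'}\operatorname{av}_{b'}\psi,\qquad\operatorname{av}_{y'}\operatorname{av}_{10b'}\psi\lesssim\operatorname{av}_{3b}\psi.$$

Suppose first that $\mathcal E(b)\le2\theta$. Subdivide $b$ into the boxes $(y,\delta_rT)$ of Lemma 3.2, and put $e_y=e$ for the exceptional $y$. Subdivide each of these using $T(e_y,r_1\ell,\varepsilon\theta)$, which is possible for a small $r_1=r_1(\varepsilon)$. The resulting boxes have mean excess $O(\sqrt\varepsilon\,\theta)$: use the lemma for the good $y$ and Cauchy–Schwarz for the others. If their width is at least $d$, then (3.2) gives
$$\operatorname{av}_bO\lesssim\Gamma\,(r_1\varepsilon)^{-c}\sqrt\varepsilon\,(d/\theta\ell)^c\,\theta.\tag{3.3}$$

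For a general box put $\theta'=\min\{1,A(\theta+\mathcal E(b))\}$, with $A$ large, and subdivide using $T(e,\theta\ell/(10\theta'),\theta')$. The new boxes have width $\theta\ell/10$ and mean square excess $O(\mathcal E(b)^2)$. Apply (3.3) to those with excess at most $2\theta'$. The others occur only if $\theta'<1$, and to them we apply (3.2). If $\theta\ell\ge10d/(r_1\varepsilon)$, we obtain
$$\operatorname{av}_bO\lesssim\Gamma\,\big(A\sqrt\varepsilon\,(r_1\varepsilon)^{-c}+A^{-1}\big)(d/\theta\ell)^c(\theta+\mathcal E(b)).$$
Choosing $A$, then $\varepsilon$, then $c$, we get (3.2) with $\Gamma/2$ for these boxes. For the narrower ones (3.2) holds with a fixed constant. Thus $\Gamma\lesssim1$.

Take $\theta=\ell=1$, project to $G$ and dilate. This proves the first assertion, on any compact set not containing the identity. It implies that the right mollification of $\nabla\varrho$ at scale $r$ is within $O(r^c)$ of $\nabla\varrho$ in $L^1$. This mollification has Euclidean Lipschitz constant $O(r^{-s})$. Taking $r=\varrho(g)^{1/(2s)}$ gives the second assertion, with a smaller $c$. ∎

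**Regularized norms.** Fix a smooth homogeneous gauge $\varrho_*$ and a smooth probability density $\varphi$ with small support. For small $h$ put
$$\varrho_h(y)=\int\varphi(g)\,\varrho\big(\delta_{h\varrho_*(y)}(g)\,y\big)\,dg,\qquad\Phi_h=\log\varrho_h.$$
Then $\varrho_h$ is smooth off the origin and homogeneous of degree one. There is $c_0\in(0,1]$ such that, on $\Omega$,
$$|\Phi_h-\log\varrho|\le h,\qquad|\nabla\varrho_h|\le1+Ch,\qquad\int_\Omega|\nabla\varrho_h-\nabla\varrho|\lesssim h^{c_0},\tag{3.4}$$
$$|Y_1\cdots Y_k\varrho_h|\lesssim h^{1-j_1-\dots-j_k}\tag{3.5}$$
for right invariant fields $Y_i\in\mathfrak g_{j_i}$ and $k\ge1$. To see this, let right invariant derivatives and derivatives of the scale fall on $\varphi$, and use $|\varrho(gy)-\varrho(y)|\le\varrho(g)$. Left invariant derivatives pass to $\varrho$, up to an error $O(h)$ from the scale, and Theorem 3.1 then gives the last bound in (3.4).

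**A monotone direction.** The polynomial vector field
$$W=E-\sum a_jX_j$$
involves only $v$-derivatives, and its coefficients vanish at $v=0$. On $\Omega$,
$$c|v|^2-Ch\le W\Phi_h\lesssim1.\tag{3.6}$$
Indeed $W\varrho_h=\varrho_h-a\cdot\nabla\varrho_h\ge\varrho-|a|-Ch$. A geodesic to $y$, parametrized on $[0,1]$, has a control with mean $a$ and $L^2$ distance $(\varrho^2-|a|^2)^{1/2}$ from the constant $a$. The endpoint map is locally Lipschitz on $L^2$, uniformly on bounded sets, and sends that constant to $(a,0)$. So $|v|^2\lesssim\varrho-|a|$.

Finally, polar coordinates give
$$\big|\{|\log\varrho|\le h,\ |v|\le\gamma\}\big|\lesssim h\gamma^m.\tag{3.7}$$

## 4. An $L^2$ estimate for matrix coefficients

The maps $z:y\mapsto x\,\delta_ty$ form a group with Lie algebra $\mathfrak h=\mathfrak g\oplus\mathbb RD$, where $[D,Y]=jY$ for $Y\in\mathfrak g_j$. It acts unitarily on $L^2(G)$ by $U(z)K=t^{-Q/2}K\circ z^{-1}$. Up to sign, elements of $\mathfrak g$ act as right invariant fields and $D$ acts as $E+Q/2$. Moreover
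$$A[K]f(x,t)=t^{-Q/2}\langle U(z)K,\bar f\rangle.$$
For a fixed compact set $\mathcal Z$ put
$$I(K,f)=\int_{\mathcal Z}|\langle U(z)K,f\rangle|^2\,dz.$$
We say that $f$ has *vertical frequency* $\Lambda$ if its Fourier transform in $v$ is supported in $\Lambda/2\le|\eta|\le2\Lambda$.

**Proposition 4.1.** *Let $\lambda,\Lambda\ge1$ and $R=\max\{\lambda,\Lambda\}$. Suppose that $f$ has vertical frequency $\Lambda$, and that $\|Y_1\cdots Y_kK\|_2\le C_k\lambda^kB$ for all $k\ge0$ and all unit vectors $Y_i\in\mathfrak g_1\oplus\mathbb RD$. Then, for every $\varepsilon>0$,*
$$I(K,f)\lesssim_\varepsilon R^{\varepsilon-2}(R/\Lambda)^{2s}B^2\|f\|_2^2.$$

*Proof.* It suffices to obtain the bound with $R^{C\varepsilon}$ in place of $R^\varepsilon$. If $\Lambda\le R^{1/2+2\varepsilon}$ this follows from Cauchy–Schwarz, so assume otherwise. We call a term *negligible* if it is $O(R^{-N})$ times the relevant norms, with $N$ as large as we wish.

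*Localization.* Let $r=R^{-(1+\varepsilon)/2}$ and fix a nonzero $\varphi\in C_c^\infty(\mathfrak h)$. For $\mu\in\mathfrak h^*$ put
$$P_\mu=\int\varphi(X)e^{-ir\mu(X)}U(\exp rX)\,dX,\qquad d\bar\mu=r^{n+1}d\mu.$$
Plancherel's theorem on $\mathfrak h$ gives, with a larger compact set $\mathcal Z'$,
$$\int\|P_\mu w\|_2^2\,d\bar\mu\approx\|w\|_2^2,\qquad I(K,f)\lesssim\int_{\mathcal Z'}\!\int|\langle U(z)P_\mu K,f\rangle|^2\,d\bar\mu\,dz.\tag{4.1}$$

For bounded $Y\in\mathfrak h$, the operator $YU(\exp rX)$ is the derivative of $U(\exp rX)$ in $X$ along a smooth field $r^{-1}(Y+O(r))$. If $|\mu|\le r^{-2}$, integration by parts shows that $r(Y-i\mu(Y))P_\mu$ has the same form as $P_\mu$, with an amplitude in a bounded subset of $C_c^\infty$. Hence
$$\big\|(Y_1-i\mu(Y_1))\cdots(Y_k-i\mu(Y_k))P_\mu w\big\|_2\lesssim r^{-k}\|w\|_2.\tag{4.2}$$

*The range of $\mu$.* Up to a negligible error we may restrict the last integral in (4.1) to
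$$\mathcal R=\{\mu:\ |\mu|\le R^{1+\varepsilon},\ \ |\mu|_{\mathfrak g'}|\ge\Lambda R^{-\varepsilon}\}.$$
Indeed, derivatives of order $k$ of $z\mapsto\langle U(z)K,f\rangle$ are $O(R^kB\|f\|_2)$. To see this, order the factors by the Poincaré–Birkhoff–Witt theorem, let those from $\mathfrak g_1\oplus\mathbb RD$ act on $K$, and move those from the ideal $\mathfrak g'$ to $f$. This disposes of $|\mu|>R^{1+\varepsilon}$.

If $|\mu|\le R^{1+\varepsilon}$ and $|\mu|_{\mathfrak g'}|<\Lambda R^{-\varepsilon}$, then by (4.2) each $v$-derivative of the compactly supported function $U(z)P_\mu K$ costs $O(\Lambda R^{-\varepsilon})$. Its pairing with $f$ is thus negligible.

*Transport.* Write $z\mu=\mu\circ\operatorname{Ad}_z^{-1}$. We claim that for each $u\in L^2$ there is $H_u\ge0$ with $\int H_u\lesssim\|u\|_2^2$ such that, for $w\in L^2$, $\mu\in\mathcal R$ and $z\in\mathcal Z'$,
$$|\langle U(z)P_\mu w,u\rangle|^2\lesssim\|P_\mu w\|_2^2\int_{|\mu'-z\mu|\le R^{1/2+3\varepsilon}}H_u(\mu')\,d\mu'+\text{negligible}.\tag{4.3}$$

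Define $\widetilde P_\mu$ like $P_\mu$, but with $r'=rR^{-\varepsilon}$ and with an amplitude that has integral one and many vanishing moments. Taylor expand $e^{-ir'\mu(Y)}U(\exp r'Y)P_\mu w$ in $Y=\operatorname{Ad}_z^{-1}X$. The moment conditions and (4.2) give
$$\widetilde P_{z\mu}U(z)P_\mu w=U(z)P_\mu w+\text{negligible}.$$
So the pairing in (4.3) is at most $\|P_\mu w\|_2\|\widetilde P_{z\mu}^*u\|_2$ plus a negligible term.

The function $\mu\mapsto\widetilde P_\mu^*u$ is the Fourier transform of an $L^2$-valued function supported in a ball of radius $O(r')$. Hence it is reproduced by convolution with a Schwartz kernel of width $1/r'$. This gives (4.3) with $H_u(\mu)=r'^{\,n+1}\|\widetilde P^*_\mu u\|_2^2$.

*Coadjoint orbits.* By (4.1) and (4.3) it remains to prove, for $\mu\in\mathcal R$ and all $\mu'$, that
$$\big|\{z\in\mathcal Z':|z\mu-\mu'|\le R^{1/2+3\varepsilon}\}\big|\lesssim R^{C\varepsilon-2}(R/\Lambda)^{2s}.\tag{4.4}$$

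Let $R_1=R^{1+\varepsilon}$, $\theta=\Lambda R^{-\varepsilon}/R_1$ and $\beta_k=|\mu|_{\mathfrak g_k}|$. Choose $i\ge2$ with $\beta_i\gtrsim\theta R_1$, and unit vectors $X\in\mathfrak g_1$, $Y\in\mathfrak g_{i-1}$ with $|\mu([X,Y])|\gtrsim\theta R_1$. For a large constant $A$, choose $j\ge2$ maximizing $\beta_j(A/\theta)^j$. Then
$$\beta_j\gtrsim_A\theta^{s-1}R_1,\qquad\beta_k\le\theta\beta_j/A\quad(k>j).$$
Take a unit vector $Z\in\mathfrak g_j$ with $\mu(Z)=\beta_j$. The Pfaffian of the form $\mu([\cdot,\cdot])$ on $X,Y,Z,D$ is
$$\mu([X,Y])\mu([Z,D])-\mu([X,Z])\mu([Y,D])+\mu([X,D])\mu([Y,Z]).$$
The first term has size $\gtrsim\theta R_1\beta_j$, and the others are $O(\theta R_1\beta_j/A)$. Thus the Pfaffian has size $\gtrsim\theta^sR_1^2$.

Consequently, at each point of $\mathcal Z'$ some $4\times4$ minor of the Jacobian matrix of $z\mapsto z\mu$ has size $\gtrsim\theta^{2s}R_1^4$. This map is rational of bounded degree in $(x,t)$. For each choice of minor, freeze the other variables and change variables, using Bézout's theorem to bound the multiplicity. This yields (4.4). ∎

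## 5. The decay estimate

We prove Proposition 2.1. Let $\lambda$ be large and $\varepsilon>0$ small, and set
$$h=\lambda^{-1-\varepsilon},\qquad\Phi=\Phi_h,\qquad\kappa=\lambda^{-c_0/(8s)},\qquad k_\tau=\vartheta(\Phi/\kappa)e^{i\tau\Phi},$$
$$\widetilde K=\lambda\Psi(\lambda\Phi)\,\vartheta(\Phi/\kappa)=\frac1{2\pi}\int\widehat\Psi(\tau/\lambda)\,k_\tau\,d\tau.$$
The difference $K^\lambda-\widetilde K$ is $O(\lambda)$ in $L^\infty$ and $O(\lambda^{-\varepsilon})$ in $L^1$. By (2.1) it is acceptable for large $p$.

Use a Littlewood–Paley decomposition in $v$ to write $f=f_0+\sum f_\Lambda$. The $f_\Lambda$ have vertical frequency $\Lambda\ge\lambda^{1-\varepsilon}$, and $\|\partial_vf_0\|_p\lesssim\lambda^{1-\varepsilon}\|f\|_p$.

**Low vertical frequencies.** Let $\nu=\lambda^{-\varepsilon/(6s)}$ and $b=1/\max\{W\Phi_\nu,\nu^{c_0/2}\}$. By (3.5), $|b|+|Wb|\lesssim\lambda^{\varepsilon/3}$ on $\Omega$. The function $1-bW\Phi$ is homogeneous of degree zero, and by (3.4), (3.6) and (3.7) its norm in $L^1(\Omega)$ is $O(\nu^{c_0/4})$. Thus $\widetilde K(1-bW\Phi)$ is $O(\nu^{c_0/4})$ in $L^1$ and $O(\lambda^2)$ in $L^\infty$. It too is acceptable for large $p$.

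The remaining kernel is $\vartheta(\Phi/\kappa)\,b\,W[\Psi_1(\lambda\Phi)]$, where $\Psi_1$ is the Schwartz primitive of $\Psi$. We integrate by parts. Since $W$ involves only $v$-derivatives, Hölder's inequality bounds the contribution of $f_0$ by
$$C\lambda^{\varepsilon/3}\,\lambda^{-1/p'}\,\lambda^{1-\varepsilon}\|f\|_p,$$
which decays for large $p$.

The map $f\mapsto M_0[\widetilde K](f-f_0)$ is bounded on $L^\infty$. So it now suffices to prove a bound $O(\lambda^{-c})$ for it in $L^2$.

**High vertical frequencies.** Define $k_\tau'$ like $k_\tau$, with $\vartheta'$ in place of $\vartheta$. Then $Ek_\tau=i\tau k_\tau+\kappa^{-1}k_\tau'$. Use (2.1), the Sobolev inequality in $t$ for $t^{i\tau}A[k_\tau]f$, and Cauchy–Schwarz in $\tau$. With $x$ in our fixed compact set, this gives
$$\|M_0[\widetilde K]f_\Lambda\|_2^2\lesssim\lambda^2\kappa^{-1}\operatorname{av}_\tau\big(I(k_\tau,\bar f_\Lambda)+I(k'_\tau,\bar f_\Lambda)\big),\tag{5.1}$$
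where $\lambda/2\le|\tau|\le2\lambda$. The two kernels are treated alike.

By (3.5), Proposition 4.1 applies with $1/h$ in place of $\lambda$ and $B=\kappa^{1/2}$. It shows that the terms with $\Lambda\ge\lambda^{1+2\varepsilon}$ contribute $O(\lambda^{-\varepsilon})$ in total. The proposition will therefore follow, for small $\varepsilon$, from
$$\operatorname{av}_\tau I(k_\tau,f)\lesssim\lambda^{C\varepsilon-2}\kappa^{5/4}\|f\|_2^2\tag{5.2}$$
for $f$ of vertical frequency $\Lambda\in[\lambda^{1-\varepsilon},\lambda^{1+2\varepsilon}]$.

**Use of the eikonal equation.** Put $\kappa_1=\kappa^{1/2}$. Split $k_\tau=k^\flat_\tau+k^\sharp_\tau$, where $k^\flat_\tau$ is the spectral projection of $k_\tau$ to $\big|\sqrt L-|\tau|\big|\le\kappa_1\lambda$. We claim that
$$\|k_\tau^\sharp\|_2\lesssim\kappa.\tag{5.3}$$

Let $e=\nabla\varrho_{\nu_1}$ with $\nu_1=\lambda^{-1/(4s)}$, so that $\operatorname{div}e=\sum X_je_j=O(\lambda^{1/2})$. By (3.4), homogeneity and $|\nabla\varrho|=1$, both $\nabla\Phi-e$ and $1-|e|^2$ are $O(\kappa^{3/2})$ in $L^2(\{|\Phi|\le\kappa\})$. Hence $\nabla k_\tau=i\tau k_\tau e+g$ with $\|g\|_2\lesssim\lambda\kappa^{3/2}$, and
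$$(L-\tau^2)k_\tau=\tau^2(|e|^2-1)k_\tau-i\tau\,e\cdot g-i\tau k_\tau\operatorname{div}e-\operatorname{div}g.$$
It follows that $\|(\lambda^2+L)^{-1/2}(L-\tau^2)k_\tau\|_2\lesssim\lambda\kappa^{3/2}$, which gives (5.3).

**Proof of (5.2).** As in §4, restrict (4.1) to $\mu\in\mathcal R$. Then split $k_\tau$. By (4.3), (4.4) and (5.3), the part $k^\sharp_\tau$ contributes $O(\lambda^{C\varepsilon-2}\kappa^2\|f\|_2^2)$.

Let $\lambda_i=i\kappa_1\lambda$, and let $f_i$ be the projection of $f$ to $\lambda_i\le\sqrt L<\lambda_{i+1}$. Left translations commute with $L$, and $P_\mu$ involves only dilations by factors $1+O(r)$. So $U(z)P_\mu k_\tau^\flat$ is orthogonal to $f_i$ unless
$$\big|\lambda_i-|\tau|/t\big|\lesssim\kappa_1\lambda.\tag{5.4}$$
For each $(z,\tau)$ this leaves $O(1)$ indices. Apply (4.3) to these $f_i$. Since $\sum_i\int H_{f_i}\lesssim\|f\|_2^2$, it suffices to prove, for fixed $i$ and $\mu'$, that
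$$\operatorname{av}_\tau\int_{\mathcal R}\|P_\mu k^\flat_\tau\|_2^2\,\big|\{z\in\mathcal Z':\ |z\mu-\mu'|\le R^{1/2+3\varepsilon},\ (5.4)\text{ holds}\}\big|\,d\bar\mu\lesssim\lambda^{C\varepsilon-2}\kappa^{5/4}.\tag{5.5}$$
By (4.1), (4.4) and (5.3) we may replace $k_\tau^\flat$ by $k_\tau$ here.

The left side vanishes unless $|\mu'|_{\mathfrak g'}|\gtrsim\lambda^{1-C\varepsilon}$. Choose $j\ge2$ maximizing $\kappa_1^{-j}|\mu'|_{\mathfrak g_j}|$, and a unit vector $Z\in\mathfrak g_j$ with $\mu'(Z)=|\mu'|_{\mathfrak g_j}|$. On the higher layers $\mu'$ is $O(\kappa_1\mu'(Z))$. Moreover
$$\kappa_1\mu'(Z)\gtrsim\kappa_1^{s}\lambda^{1-C\varepsilon}\ge R^{1/2+3\varepsilon}.$$
Now $\operatorname{Ad}_zZ$ equals $t^jZ$ modulo higher layers. So, whenever the set in (5.5) is nonempty, $\mu(Z)=t^j\mu'(Z)(1+O(\kappa_1))$ for some $t$ satisfying (5.4). Thus
$$\big|\mu(Z)-\beta|\tau/\lambda|^j\big|\lesssim\kappa_1\beta,\qquad\beta=\mu'(Z)(\lambda/\lambda_i)^j.$$

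In view of (4.4) it remains to show, for a fixed nonnegative Schwartz function $\psi$, that
$$\operatorname{av}_\tau\int\|P_\mu k_\tau\|_2^2\ \psi\Big(\frac{\mu(Z)-\beta|\tau/\lambda|^j}{\kappa_1\beta}\Big)d\bar\mu\lesssim\kappa\,\kappa_1^{1/2}.\tag{5.6}$$
Expand $\psi$ by Fourier inversion. For real $\alpha$, Plancherel's theorem expresses $\int e^{i\alpha\mu(Z)}\|P_\mu k_\tau\|_2^2\,d\bar\mu$ as an integral of inner products $\langle U(z_1)k_\tau,U(z_2)k_\tau\rangle$, against a measure of bounded mass that does not depend on $\tau$.

Each such inner product has the form $\int q(y)e^{i\tau\Delta(y)}dy$. Here $q$ and the real function $\Delta$ do not depend on $\tau$, and $\int|q|\lesssim\kappa$. The left side of (5.6) is therefore at most
$$C\kappa\int|\widehat\psi(\alpha)|\,\sup_{\Delta\in\mathbb R}\Big|\operatorname{av}_\tau e^{i(\tau\Delta-\alpha|\tau/\lambda|^j/\kappa_1)}\Big|\,d\alpha.$$
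Since $j\ge2$, van der Corput's lemma bounds the supremum by $C(\kappa_1/|\alpha|)^{1/2}$. This proves (5.6), and with it Proposition 2.1. ∎

## 6. Estimates for thin annuli

We prove Proposition 2.2. For dyadic $\gamma\lesssim1$ let $\chi$ be a smooth nonnegative cutoff to $|v|\approx\gamma$, chosen so that these cutoffs sum to one. By (3.7), $\|M_0[\chi\alpha_h]\|_\infty\lesssim\gamma^m$. We shall show that
$$\|M_0[\chi\alpha_h]\|_2\lesssim h^{-C\varepsilon}\gamma^{m/2-s}.\tag{6.1}$$
Interpolation then gives the bound $h^{-C\varepsilon}\gamma^{m-(m+2s)/p}$ on $L^p$, which is summable in $\gamma$ when $p>1+2s/m$.

Cauchy–Schwarz and (3.7) show that a kernel of size $O(h^{-1})$ supported in $\{|\log\varrho|\lesssim h,\ |v|\lesssim\gamma\}$ satisfies
$$\|M_0[K]\|_2\lesssim\gamma^mh^{-1/2}.\tag{6.2}$$
This proves (6.1) when $h\gtrsim\gamma^2$.

Let $\Theta$ decrease smoothly from $1$ to $0$ on $[-3,3]$, with $\Theta'<0$ on $[-2,2]$. Put
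$$\Theta_h=\Theta(\Phi_h/h),\qquad F_h=-\chi\,W\Theta_h,\qquad N(h)=\|M_0[F_h]\|_2.$$
By (3.4) and (3.6), for a small constant $c$,
$$F_h\gtrsim\gamma^2\chi\alpha_h\qquad\text{if }h\le c\gamma^2.\tag{6.3}$$
It therefore suffices to prove
$$N(h)\lesssim h^{-C\varepsilon}\gamma^d,\qquad d=m/2+2-s.\tag{6.4}$$
Note that $d\le m-\frac12$. Let $h'=h^{1-\varepsilon}$. If $h'\ge\gamma$, or if $h$ is bounded below, then (6.4) follows from (6.2). So assume that $h$ is small and $h'<\gamma$.

The function $b=\Theta_h-\Theta_{h'}$ is bounded and supported in $|\log\varrho|\le4h'$, and $F_h-F_{h'}=-\chi Wb$. Integrate by parts. The divergence of $\chi W$ is bounded, so by (6.2) it contributes $O(\gamma^m)$.

What remains is a finite sum of terms $q(x,t)A[K](\partial_{v_l}f)$, with $q$ bounded and $K=P\chi b$. Here $P$ is a polynomial vanishing at $v=0$, so $|P|\lesssim\gamma$ on the support of $K$. Decompose $f=f_0+\sum f_\Lambda$ as in §5, now with $\Lambda\ge\Lambda_0=\gamma/h'$.

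Consider $f_0$. If $4h'\le c\gamma^2$, then (6.3) gives $|K|\lesssim\Lambda_0^{-1}F_{4h'}$, so the contribution is $O(N(4h'))$. Otherwise (6.2) bounds it by $C\Lambda_0\gamma^{m+1}h'^{1/2}\lesssim\gamma^m$.

For $f_\Lambda$ apply Proposition 4.1 to $K$ and to $hEK$, with $\lambda=1/h$ and $B^2=\gamma^{m+2}h'$. Its hypotheses hold by (3.5) and (3.7). The Sobolev inequality in $t$ bounds the square of the norm by
$$C\lambda\,R^{\varepsilon-2}(R/\Lambda)^{2s}B^2\Lambda^2\lesssim R^\varepsilon h^{-C\varepsilon}\gamma^{2d},$$
since $R/\Lambda\lesssim h^{-\varepsilon}/\gamma$. We use this for the $O(\log\lambda)$ values $\Lambda\le\lambda^{s+1}$. For larger $\Lambda$, note that each $v$-derivative of $K$ costs $O(\lambda^s)$. Integration by parts then bounds the total by $CB\lesssim\gamma^d$.

We have shown that
$$N(h)\le N(h')+CN(4h')+C_\varepsilon h^{-C\varepsilon}\gamma^d.$$
This recursion terminates after $O_\varepsilon(\log\log\frac1h)$ steps, and (6.4) follows. ∎

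## 7. Groups of step two

We prove Proposition 2.3. Two facts from sub-Riemannian geometry are needed.

* In step two, $\varrho$ is Lipschitz on $\Omega$ in the Euclidean metric [4].
* At a point of differentiability of $\varrho$, the minimizing geodesic is normal and its final covector is $d\varrho$ [2].

For such a point $y\in S$, let $\zeta(y),\beta(y)\in\mathfrak g^*$ be the right and left trivializations of $d\varrho(y)$. They are bounded, and their restrictions to $\mathfrak g_1$ have unit length. The right trivialization is conserved along normal geodesics, so
$$y=\operatorname{Exp}\zeta(y)=(\operatorname{Exp}(-\beta(y)))^{-1},$$
where $\operatorname{Exp}$ is the real analytic sub-Riemannian exponential map. Hence each of $\zeta,\beta$ is a Lipschitz function of the other, and $y$ is a Lipschitz function of either.

By density, every point of $S$ is $\operatorname{Exp}\zeta$ with $|\zeta|\le C$ and $|\zeta|_{\mathfrak g_1}|=1$. Therefore $\varrho(y)$ is the least $t$ for which $y=\delta_t\operatorname{Exp}\zeta$ with such a $\zeta$. So $\varrho$ is subanalytic on $\Omega$ (cf. [3]). In particular it is $C^1$ on an open set of full measure, whose points we call regular. Extend $\zeta$ and $\beta$ to this set so that they are constant on dilation orbits.

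**Decomposition of the annulus.** Let $h$ be small. A dyadic cube $q$ of side $\ell\le h^{1/2}$ is *flat* if $\zeta$ oscillates by at most $C_0\theta$ on the regular points of $2q$, where $\theta=h/\ell$. We take $C_0\ge8$ so large that all cubes of side at most $h$ are flat.

Cover the support of $\alpha_h$ by maximal flat cubes. Choose a regular point $y_q\in q$, and let $l_q$ be the first order Taylor polynomial of $\varrho-1$ at $y_q$. Then $|\varrho-1-l_q|\lesssim h$ on $2q$.

Fix $\ell$. Cover the range of $\zeta$ by $O(\theta^{1-n})$ boundedly overlapping balls $B$ of radius $\theta$, and assign each $q$ to a ball containing $\zeta(y_q)$. We claim that
$$\#\{q\text{ assigned to }B\}\lesssim(\theta/\ell)^{n-2}.\tag{7.1}$$

These cubes lie in a Euclidean ball of radius $O(\theta)$, which settles the largest $\ell$. Otherwise the parent of $q$ is not flat, so $q$ is within $O(\ell)$ of the boundary of $\{\zeta\in B\}$. This boundary is dilation invariant, so its intersection with $S$ has dimension at most $n-2$. These intersections form a subanalytic family as $B$ varies. The uniform covering estimates for such families [26, Ch. 5] give (7.1).

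Choose a Schwartz function $\psi\ge0$, with compactly supported Fourier transform and at least $1$ on a large interval. Choose bump functions $\chi_q$ equal to $1$ on $q$ and supported in $2q$. Then
$$\alpha_h\le\sum_qh^{-1}\psi(l_q/h)\chi_q.$$
Split $\psi=\psi_0+\psi_1$ by a smooth cutoff in frequency at $h^\varepsilon$. For each $\ell$, the terms with $\psi_0$ sum to
$$O\Big(\sum_{1\le2^k\le h^{\varepsilon-1}}2^{-k}\alpha_{2^kh^{1-\varepsilon}}\Big).$$

Let $K_B$ be the sum of the terms with $\psi_1$ over the cubes assigned to $B$, and let $K=\sum_BK_B$. By (7.1),
$$\|K_B\|_1+h\|EK_B\|_1\lesssim\theta^{n-2}\ell,\qquad\|K\|_1+\|EK\|_1\lesssim\theta^{-2}.\tag{7.2}$$

**Almost orthogonality.** Let $T_Bf=A[K_B]f(\cdot,1)$. The kernels of $T_B^*T_{B'}$ and $T_BT_{B'}^*$ are superpositions of oscillatory integrals in $y$, with phases
$$\tau l_q(gy)-\tau'l_{q'}(y)\qquad\text{or}\qquad\tau l_q(yg)-\tau'l_{q'}(y).$$
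Here $h^{\varepsilon-1}\lesssim|\tau|,|\tau'|\lesssim h^{-1}$, and the amplitudes are smooth at scale $\ell$.

Let $\tau_*=\max\{|\tau|,|\tau'|\}$. In the left trivialization the first phase has gradient $\tau\beta(y_q)-\tau'\beta(y_{q'})+O(\ell\tau_*)$. Its size is $\gtrsim\tau_*\Delta$ if
$$\Delta=\min_\pm|\beta(y_q)\pm\beta(y_{q'})|\ge h^{-2\varepsilon}\theta.$$
Higher derivatives of the phase are $O(\tau_*)$. Each integration by parts thus gains $(\tau_*\Delta\ell)^{-1}+(\tau_*\Delta^2)^{-1}\lesssim h^\varepsilon$. The second phase is treated in the same way, with $\zeta$ in place of $\beta$.

So for each $B$ both products have norm $O(h^N)$ for every $N$, except for $O(h^{-C\varepsilon})$ balls $B'$. The same applies to the kernels $hEK_B$. The Cotlar–Stein lemma, scaling, the Sobolev inequality in $t$ and (7.2) now give
$$\|M_0[K]\|_2\lesssim h^{-1/2-C\varepsilon}\,\theta^{n-2}\ell=h^{1/2-C\varepsilon}\theta^{n-3}.$$
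By Lemma 2.4 the same bound holds for $M[K]$, and $M[K]$ has weak type $(1,1)$ with constant $O(h^{-\varepsilon}\theta^{-2})$.

**Conclusion.** Since $n\ge3$, we may interpolate at $p=n/(n-1)$. As $\theta\ge h^{1/2}$, we obtain
$$\|M[K]\|_p\lesssim h^{-C\varepsilon}(\theta^{-2})^{1-2/n}(h^{1/2}\theta^{n-3})^{2/n}=h^{-C\varepsilon}(h/\theta^2)^{1/n}\le h^{-C\varepsilon}.$$
Put $N^*(h)=\sup_{h\le h'\le1}\|M[\alpha_{h'}]\|_p$. Summing over $\ell$ gives
$$N^*(h)\lesssim_\varepsilon\log\tfrac1h\ \big(N^*(h^{1-\varepsilon})+h^{-C\varepsilon}\big).$$
After $O_\varepsilon(\log\log\frac1h)$ iterations we reach a scale at which $M[\alpha_h]\lesssim M_{HL}$. Hence $N^*(h)\lesssim_\varepsilon h^{-C\varepsilon}$, which proves Proposition 2.3. ∎
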